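# Every open Riemann surface is a complete embedded minimal surface in $\mathbb R^4$

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

An *embedding* is an immersion that is a homeomorphism onto its image. Riemann surfaces are connected.

Alarcón, Forstnerič and López [AFL] proved that every open Riemann surface has a proper conformal minimal embedding into $\mathbb R^5$. They asked whether $\mathbb R^4$ suffices (Problem 1.3), and noted that the question seems nontrivial even without properness. It is the minimal surface version of the Forster–Bell–Narasimhan problem on embedding Riemann surfaces in $\mathbb C^2$. The difficulty is that double points of surfaces in $\mathbb R^4$ are stable.

The best previous results known to me are these.

- Special classes of Riemann surfaces embed in $\mathbb R^4$ as complex curves [W, FW1, FW2] or as minimal graphs over planar domains [AFeL]. Every topological type occurs if the complex structure is not prescribed [AL1].
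- If conformality is dropped, Greene and Wu [GW] gave proper harmonic embeddings of all open Riemann surfaces into $\mathbb R^5$. Alarcón and López [AL2] lowered the dimension to $4$ and asked whether this is optimal. In $\mathbb R^3$ there are special families of examples [CLW].

We settle the embedding problem in $\mathbb R^4$ with completeness in place of properness.

**Theorem.** *Every open Riemann surface $M$ admits a complete conformal minimal embedding $u=(u_1,u_2,u_3,u_4):M\to\mathbb R^4$ such that $v=(u_1,u_2,u_3):M\to\mathbb R^3$ is already an embedding. In particular, every open Riemann surface has a harmonic embedding into $\mathbb R^3$.*

Both dimensions are optimal. A surface of positive genus does not embed in $\mathbb R^2$. A complete, simply connected, embedded minimal surface in $\mathbb R^3$ is a plane or a helicoid [CM, MR], so it is never conformally the disc.

Properness is not asserted. The proper form of the problem in [AFL] is not decided here, nor is the conjecture in [AL2] that the disc has no *proper* harmonic embedding into $\mathbb R^3$.

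**Method.** We start from the idea behind Wold's embedding technique [W], as used by Lárusson and Ritter [LR]. One requires the boundary curves to have a *nice projection* (see also [KLW]) and then shears along the fibres of that projection. Lárusson and Ritter use one of two projections, according to the situation. Here each boundary arc gets its own projection, and we require all the fibres through the boundary to be disjoint. The main point is that this property can be restored after the surface has been enlarged by an arbitrary prescribed amount.

Our shears are deformations of López–Ros type [LoR], which fix two coordinates (compare [AFeL]). Deforming different coordinates on different pieces is also the strategy of [AL2]. Lemma 5 is a variant of the method of exposing points in [FW1]. Lemma 8 is in the spirit of Jorge and Xavier [JX].

## 2. Conventions and quoted results

A *region* is a compact connected subsurface of $M$ bounded by finitely many Jordan curves. A *domain* is a region whose boundary is piecewise smooth without cusps. A compact set is *Runge* if its complement has no relatively compact component.

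"CMI" means conformal minimal immersion into $\mathbb R^4$, that is, a harmonic immersion with $\sum(\partial u_j)^2=0$. A CMI on a compact set is defined on a neighbourhood of it. All our CMIs are *nondegenerate*: the forms $\partial u_1,\dots,\partial u_4$ are linearly independent over $\mathbb C$. This persists under close approximation on any fixed disc.

We write $v,v'$ for the first three components of $u,u'$. If $(a,b,t)$ are coordinates on $\mathbb R^3$, the coordinate vectors are $\mathbf a,\mathbf b,\mathbf t$. The components of $v$ are also written $a,b,t$, and those of $v'$ are written $a',b',t'$.

Besides classical function theory, including the Bishop–Mergelyan theorem and the measurable Riemann mapping theorem, we use two results.

**(M) Mergelyan theorem for minimal surfaces** [AFL, §5]. Let $S\subset M$ be a Runge set consisting of a smoothly bounded domain, possibly with a smooth arc attached transversally at its ends. Let $u:S\to\mathbb R^4$ be smooth, and a CMI near the domain. Let $\Phi$ be a smooth nowhere vanishing $\mathbb C^4$-valued $(1,0)$-form along $S$ such that $\sum\Phi_j^2=0$, $\Phi=2\partial u$ near the domain, and $\operatorname{Re}\Phi=du$ along the arc. Then there are CMIs $u^{(k)}$ on $M$ with $u^{(k)}\to u$ and $2\partial u^{(k)}\to\Phi$ uniformly on $S$.

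**(S) Splitting lemma** [F, Theorem 4.1]. Let $A,B\subset M$ be compact, with $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Let $\gamma$ be an injective holomorphic map, sufficiently close to the identity on a fixed neighbourhood of $A\cap B$. Then $\gamma=\beta\circ\alpha^{-1}$ near $A\cap B$, where $\alpha$ and $\beta$ are injective holomorphic maps on fixed neighbourhoods of $A$ and $B$. They tend to the identity as $\gamma$ does.

## 3. Shears of minimal surfaces

**Lemma 1.** *Let $F\subset N$ be regions whose inclusion is a homotopy equivalence. Let $u$ be a CMI on $N$, and let $(a,b,t)$ be Euclidean coordinates on $\mathbb R^3$. In each of the following situations there is a CMI $u'$ on $N$ with $a'=a$ and $t'=t$, arbitrarily $C^1$-close to $u$ on $F$, with the stated properties.*

*(a) Let $\Delta\subset N\setminus F$ be a closed disc, $h$ a harmonic function without critical points near $\Delta$, and $R>0$. Then $b'>R$ on $\Delta$, and $(b'-C)/T$ is arbitrarily $C^1$-close to $h$ on $\Delta$ for some constants $C$ and $T>R$. The approximations hold on fixed neighbourhoods of $F$ and $\Delta$.*

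*(b) Let $F$ be a domain, and let $\lambda\subset N$ be a smooth arc meeting $F$ only at one endpoint, on which $(\partial a)^2+(\partial t)^2$ has no zeros. Then $v'|_\lambda$ is arbitrarily $C^1$-close to $v|_\lambda$, and $u'(\lambda)$ has length greater than $2$.*

*Proof.* Work on an open neighbourhood $\Omega$ of $N$ that deformation retracts onto $N$. In case (a), enlarge $F$ and $\Delta$ slightly to smoothly bounded sets, and join them by an arc $\lambda$ in $\Omega$. Let $S=F\cup\lambda\cup\Delta$ in case (a), and $S=F\cup\lambda$ in case (b). Then $S$ is Runge in $\Omega$ and is a deformation retract of it.

Put $X=b+iu_4$, $\xi=\partial X$ and $\eta=\partial\bar X$. Then
$$dX=\xi+\bar\eta,\qquad \xi+\eta=2\partial b,\qquad \xi\eta=-(\partial a)^2-(\partial t)^2 .$$
Choose a holomorphic $1$-form $\xi_0$ on $\Omega$ having the same zero divisor as $\xi$ on $F$ and no other zeros. For a zero-free holomorphic function $\chi$ put
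$$\xi'=\chi\xi_0,\qquad \eta'=\xi\eta/\xi'.$$
Both forms are holomorphic. If $\xi'+\bar\eta'$ is exact, we replace $X$ by the primitive agreeing with $X$ at a point of $F$. This gives a conformal harmonic map $u'$. It is an immersion off $F$ because $\xi'\neq0$ there, and on $F$ if it is close to $u$.

We first define a continuous zero-free model $\chi_0$ on $S$, with $\chi_0=\xi/\xi_0$ on $F$. Let $\tau$ parametrize $\lambda$, starting from $F$.

In case (a), put $\chi_0=2T\partial h/\xi_0$ on $\Delta$. There $\operatorname{Re}(\xi'+\eta')=T\,dh+O(1/T)$, and we fix $T$ large. Extend $\chi_0$ over $\lambda$ so that $\xi'(\partial_\tau)>0$ on a subarc. Multiplying $\chi_0$ by a large positive function on that subarc makes $\int_\lambda\operatorname{Re}(\xi'+\eta')$ as large as we wish. This will give $b'>R$ on $\Delta$.

In case (b), let $\xi'(\partial_\tau)$ and $\eta'(\partial_\tau)$ be continuous roots of
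$$\zeta^2-(b_\tau+i\sigma(\tau))\zeta+\xi(\partial_\tau)\eta(\partial_\tau)=0 .$$
Here $\sigma$ is a continuous real function, with initial value chosen so that the roots start at $\xi(\partial_\tau)$ and $\eta(\partial_\tau)$. The roots never vanish, so they define $\chi_0$. In this model $b'_\tau=b_\tau$, while conformality shows that the speed of $u'$ is at least $|2\partial b'(\partial_\tau)|\ge|\sigma|$. Take $\int|\sigma|\,d\tau>2$.

Now approximate $\chi_0$ uniformly on $S$ by a zero-free $\tilde\chi\in\mathcal O(\Omega)$. To do so, divide by a zero-free holomorphic function in the same homotopy class and apply Mergelyan's theorem to a logarithm.

It remains to correct the periods. Take loops $c_1,\dots,c_l\subset F$ forming a homology basis, whose union is a Runge graph, and each containing an arc disjoint from the others. The real linear map
$$\mathcal O(\Omega)\ni g\longmapsto\Big(\int_{c_j}g\xi-\overline{\int_{c_j}g\eta}\Big)_j\in\mathbb C^l$$
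is onto. Otherwise, for some $(w_j)\ne0$, we would have $\operatorname{Re}\sum_j\int_{c_j}g\,(w_j\xi-\bar w_j\eta)=0$ for all $g$. Mergelyan's theorem would then give $w_j\xi=\bar w_j\eta$ for every $j$, contrary to nondegeneracy.

Choose a finite-dimensional real subspace on which this map is an isomorphism. The map is the derivative at $g=0$ of the periods of $\xi'+\bar\eta'$ for $\chi=\chi_0e^g$, and these periods vanish at $g=0$. By the implicit function theorem, the periods vanish for $\chi=\tilde\chi e^g$ with some $g$ in this subspace, and $g\to0$ as $\tilde\chi\to\chi_0$. ∎

## 4. Nice boundaries

In Sections 4–8 we fix a compact set $K\subset\mathbb R^3$ and a relatively compact open set $W\subset M$. We say that $u'$ *approximates* $u$ if it can be chosen arbitrarily $C^1$-close to $u$ on $\overline W$.

Let $u$ be a CMI on a domain $P$. A *colouring* is a decomposition of $\partial P$ into finitely many sets $A_i$ with disjoint interiors, together with pairwise nonparallel *directions* $d_i\in\mathbb R^3\setminus\{0\}$. Each $A_i$ is a finite disjoint union of closed arcs and closed curves. A point having two colours is a *vertex*. Let $\pi_i$ be the projection along $d_i$, and put
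$$L_i(x)=v(x)+\mathbb Rd_i,\qquad \ell_{ij}(x)=\det(d_i,d_j,v(x)).$$
For $i\neq j$, the lines $L_i(x)$ and $L_j(y)$ meet exactly when $\ell_{ij}(x)=\ell_{ij}(y)$. Note that $\ell_{ij}$ depends only on $\pi_iv$.

**Definition.** A coloured pair $(P,u)$ is *nice* if the following hold.

- **(N0)** $\overline W\subset\operatorname{int}P$, the map $v$ embeds $P$, and $v(P\setminus W)\cap K=\emptyset$.
- **(N1)** For $x\in A_i$, the line $L_i(x)$ is transverse to $v$ at $x$, misses $K$, and meets $v(P)$ only at $v(x)$.
- **(N2)** If $i\ne j$, $x\in A_i$, $y\in A_j$ and $x\neq y$, then $\ell_{ij}(x)\ne\ell_{ij}(y)$.
- **(N3)** At a vertex in $A_i\cap A_j$, the two one-sided derivatives of $\ell_{ij}$ along the oriented boundary are nonzero and have the same sign.

**Thickening and stability.** Let $A\subset S$ be compact. A smooth map $f$ into a plane is *single-sheeted along $A$ in $S$* if it is a local diffeomorphism at each point of $A$, and $f(x)\ne f(y)$ for $x\in A$, $y\in S\setminus\{x\}$. Apart from the condition on $K$, (N1) says that $\pi_iv$ is single-sheeted along $A_i$ in $P$.

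Single-sheetedness passes to small neighbourhoods of $A$ and $S$. Niceness persists under $C^1$-small changes of $v$, small changes of the directions, and piecewise $C^1$-small changes of the boundary. Both statements follow from compactness: violating pairs $(x,y)$ could accumulate only on the diagonal, where the conditions on derivatives exclude them.

**Sides.** A smooth arc in $A_i$ is *flat* if its image under $v$ lies in a plane parallel to $d_i$. A *side* is a colour consisting of one flat arc. A *polygon* is a nice pair all of whose colours are sides.

After a small perturbation of $u$ or of the directions, we can *reflatten* a side. This means replacing it by the nearby arc with the same endpoints that $\pi_iv$ maps to a segment. In this way we can make any side *generic*: no other direction is parallel or orthogonal to its plane.

**Defects.** Our constructions will violate (N2) in one specific way. A *defect* between colours $i$ and $j$ consists of two distinct vertices $q,\tilde q\in A_i\cap A_j$ with $\ell_{ij}(q)=\ell_{ij}(\tilde q)$, such that $A_i$ lies on the same side of this level near both. A pair is *nice up to defects* if the only violations of (N0)–(N3) are the corresponding pairs $(q,\tilde q)$ and $(\tilde q,q)$ in (N2).

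**Lemma 2.** *Suppose $(P,u)$ is nice up to defects, and colour $i$ occurs in at most one defect. After an arbitrarily $C^0$-small change of $A_i$ fixing its endpoints, we can divide $A_i$ into sides, with directions arbitrarily close to $d_i$, so that the pair is nice up to the defects not involving $i$.*

In particular, every nice pair can be made into a polygon.

*Proof.* Take affine coordinates with $d_i=\mathbf b$, and use $(a,t)$ as a chart near $A_i$. Round the corners of $A_i$ other than its endpoints. Then replace each component by a fine inscribed polygonal curve with nearly equal edges. By thickening and stability, neither operation creates new violations.

Let $s_k$ be the edges and $p_k$ their midpoints in the $(a,t)$-plane. For a fine enough subdivision we have:

$(*)$ The function $\langle p_k-p_l,\cdot\rangle$ has disjoint ranges on $s_k$ and $s_l$ if these edges are disjoint. If they are adjacent, its derivative along $s_k\cup s_l$ is nonzero and of constant sign.

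Indeed, disjoint edges satisfy $|p_k-p_l|>(|s_k|+|s_l|)/2$, and adjacent edges are nearly collinear.

Let $J$ be one of the two rotations of the $(a,t)$-plane by a right angle, and fix a point $p_*$ in that plane. Give $s_k$ the direction
$$d^{\,k}=\mathbf b+\varepsilon J(p_k-p_*)$$
and reflatten it. As $\varepsilon\to0^+$, the new sides converge in $C^1$ to the edges, and
$$\varepsilon^{-1}\det(d^{\,k},d^{\,l},v)\longrightarrow\pm\langle p_k-p_l,(a,t)\rangle$$
in $C^1$. So $(*)$ gives (N2) and (N3) among the new colours. All other conditions persist by stability, except possibly near a defect $q,\tilde q$ between $i$ and another colour $j$.

If there is such a defect, choose the coordinates at the outset so that $d_j=\mathbf a$ and $t(q)=t(\tilde q)=0$. Arrange that $t\le0$ on $A_i$ and $t\ge0$ on $A_j$ near both vertices. By (N1), $a(q)\neq a(\tilde q)$ and $b(q)\ne b(\tilde q)$.

Let $p_*$ be the midpoint of the projections of $q$ and $\tilde q$. Let $m,\tilde m$ be the $t$-components of $J(p_k-p_*)$ for the edges ending at $q,\tilde q$. They are nonzero and have opposite signs. Choose $J$ so that $m\,(b(\tilde q)-b(q))<0$.

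For the side ending at $q$, the function in (N2) against colour $j$ is $\pm(t-\varepsilon mb)$. If $x$ lies on this side near $q$ and $y\in A_j$ is near $\tilde q$, then
$$t(y)-t(x)-\varepsilon m\,(b(y)-b(x))>0 .$$
The same argument applies with $q$ and $\tilde q$ exchanged. The defect has therefore disappeared. ∎

## 5. Crossing a flat arc

**Lemma 3.** *Let $(P,u)$ be nice, and let $\alpha\subset A_0$ be a flat arc containing no vertex. Choose Euclidean coordinates with $d_0$ parallel to $\mathbf b$ and $t=0$ on $\alpha$. Assume:*

1. *No direction is parallel to $\mathbf a$. Moreover $t\le0$ on $A_j$ for every colour $j$, including $0$, whose direction is parallel to the plane $t=0$.*
2. *$D$ is a closed disc with $D\cap P=\alpha$, and $u$ is a CMI on the domain $P\cup D$. We have $t>0$ on $D\setminus\alpha$, and the rest of $\partial D$ leaves both ends of $\alpha$ transversally.*
3. *$h$ is harmonic near $D$, and $(h,t)$ embeds $D$ in $\mathbb R^2$.*

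*Fix a sufficiently small $\delta>0$ and put $D^+=D\cap\{t\ge\delta\}$. Let $u'$ be a CMI on $P\cup D$ with $a'=a$ and $t'=t$. Suppose that $u'$ is sufficiently close to $u$ near $P$, that $b'$ is sufficiently large on $D^+$, and that $(b'-C)/T$ is sufficiently $C^1$-close to $h$ near $D^+$ for some constants $C$ and $T>0$.*

*Let $D'$ be a disc with $D\cap\{t\le2\delta\}\subset D'\subset D$ such that $P\cup D'$ is a domain. Give the arc $\partial D'\cap\{t\ge\delta\}$, called the roof, a new colour with direction $\mathbf a$. Give the other two new boundary arcs colour $0$. Then $(P\cup D',u')$ is nice up to one defect, between colour $0$ and the roof.*

*Proof.* Put $D^-=D\cap\{t\le\delta\}$. This set shrinks to $\alpha$ as $\delta\to0$. So for small $\delta$:

- $(a,t)$ is single-sheeted along $D^-$ in $P\cup D^-$;
- the lines through $v(D^-)$ parallel to $\mathbf b$ miss $K$;
- $\ell_{0j}(D^-)\cap\ell_{0j}(A_j)=\emptyset$ for $j\ne0$;
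- $\partial D\cap\{0<t\le2\delta\}$ consists of two arcs along which $dt\ne0$.

These properties are unchanged when $u$ is replaced by $u'$.

*Conditions (N0) and (N1).* The value of $t$ determines whether a point of $D$ lies in $D^-$ or in $D^+$. Hence $(a,t)$ is single-sheeted along $D^-$ in all of $P\cup D$. The map $(b',t)$ embeds $D^+$, and $b'$ is larger on $D^+$ than on $P$. Hence $(b',t)$ is single-sheeted along $D^+$ in $P\cup D$. The lines through $v'(D^+)$ parallel to $\mathbf a$ miss $K$ because $b'$ is large. This proves (N0), and (N1) on the new arcs.

We must also check that the lines through the old boundary miss $v'(D\setminus\alpha)$. For colour $0$, this holds because $t\le0$ on $A_0$. For $j\neq0$, the lines miss $v'(D^-)$ by the condition on $\ell_{0j}$. They meet the cylinder over the fixed compact set $(a,t)(D)$ in a uniformly bounded set, so they also miss $v'(D^+)$ when $b'$ is large.

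*Conditions (N2) and (N3).* Among the old colours these follow from stability and the condition on $\ell_{0j}$.

For the roof and an old colour $j\ne0$, the relevant function is $\pm(d_j^t\,b'-d_j^b\,t)$, where superscripts denote components. If $d_j^t\ne0$, its absolute value is large on the roof and bounded on $A_j$. If $d_j^t=0$, it is a nonzero multiple of $t$, and assumption 1 applies.

For the roof and colour $0$, the relevant function is a multiple of $t$. We have $t\ge\delta$ on the roof and $t\le\delta$ on colour $0$. Equality holds only at their two common vertices, where (N3) holds. This is the defect. ∎

Two applications of Lemma 3 absorb an arbitrary disc. The first shear prepares the coordinate that must be positive for the second.

**Lemma 4.** *Let $\alpha$ be a generic side of a nice pair $(P,u)$. Let $\Delta$ be a closed disc such that $\Delta\cap P$ is an arc $\beta$ in the interior of $\alpha$. Suppose $u$ is a CMI on $P\cup\Delta$, and let $Z\subset\operatorname{int}(P\cup\Delta)$ be compact.*

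*Then there is a nice pair $(P',u')$ with $Z\subset\operatorname{int}P'$ and $P'$ isotopic to $P$. Outside an arbitrarily small neighbourhood of $\alpha\cup\Delta$, the domain is unchanged. The other colours are retained, and $u'$ is arbitrarily close to $u$ near them and near $\overline W$.*

*Proof.* Choose Euclidean coordinates such that $\alpha$ has direction $\mathbf b$, $t=0$ on $\alpha$, and $t>0$ on its outer side. Near $\alpha$ take a holomorphic coordinate $x+iy$ with $y=t$.

*Step 1: two discs.* Let $H_r=\{\zeta:|\zeta|\le r,\ \operatorname{Im}\zeta\ge0\}$. Take a conformal map $G:\Delta\to H_1$ with $G(\beta)=[-1,1]$, and extend it by reflection across the interior of $\beta$. Choose $r<r_1<r_2<1$ with $|G|<r$ on $Z\cap\Delta$. Along the $x$-interval $I=G^{-1}[-r_1,r_1]$ we have
$$\operatorname{Im}G=\kappa(x)y+O(y^2),\qquad\kappa>0 .$$

By Runge's theorem, choose $G_1\in\mathcal O(M)$ such that $g=\operatorname{Im}G_1|_I$ satisfies
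$$g>0,\qquad g_x>0,\qquad(g/\kappa)_x>0 .$$
It suffices to make $g$ close in $C^1$ to $e^{cx}$ with $c$ large. The expression $\kappa_xY-g_x$ is affine in $Y$, and it is negative at $Y=0$ and at $Y=g/\kappa$. It is therefore negative for $0\le Y\le\rho g/\kappa$, for some $\rho>1$.

For small $s>0$ put
$$G_s=G-sG_1,\qquad h=\operatorname{Im}G_s,\qquad D=\{x\in I,\ 0\le y\le s\rho g/\kappa\}.$$
As $s\to0$, we have $h(x,sY)/s\to\kappa Y-g$ in $C^1$. Hence $h_x<0$ and $h_y>0$ on $D$. The horizontal slices of $D$ are intervals, since $g/\kappa$ is increasing. So $(h,t)$ embeds $D$. The zero set of $h$ in $D$ is a graph over $I$, strictly between the bottom and the top of $D$.

For small $s$, the map $G_s$ is univalent on a fixed neighbourhood of $G^{-1}(H_{r_2})$. The disc $E=G_s^{-1}(H_r)$ is disjoint from $P$, and its base lies in the interior of the zero graph. Moreover
$$Z\subset\operatorname{int}\big(P\cup(D\cap\{h\le0\})\cup E\big).$$
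Fix such an $s$.

*Step 2: the shear along $\mathbf b$.* Lemma 3 applies to $I$, $D$ and $h$, since assumption 1 holds by genericity. Take $\delta$ so small that the zero graph lies above $t=2\delta$. For small $\delta'>0$, the disc
$$\Delta'=G^{-1}\big(H_{r_2}\cap\{\operatorname{Im}\zeta\ge\delta'\}\big)$$
contains $D^+\cup E$ in its interior.

Apply Lemma 1(a) with $F=P$ and $N=P\cup\Delta$, using the disc $\Delta'$, the function $h$, and a large $R$. On $\Delta'$ we obtain
$$b'-C=T\operatorname{Im}\tilde G,$$
where $\tilde G$ is holomorphic and as close to $G_s$ as we wish.

Let $D'$ be the part of $D$ below the perturbed zero graph, and let $E'=\tilde G^{-1}(H_r)$. We still have $Z\subset\operatorname{int}(P\cup D'\cup E')$. By Lemma 3, the pair $(P\cup D',u')$ is nice up to one defect. Remove it by applying Lemma 2 to the colour with direction $\mathbf b$. The roof is untouched, and $E'$ still meets the resulting domain $P_1$ exactly in its base.

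*Step 3: the shear along $\mathbf a$.* The base of $E'$ is a flat arc of the roof, lying in the plane $b=C$. Apply Lemma 3 to $(P_1,u')$ and $E'$, with $(t,a,b-C)$ in the roles of $(a,b,t)$ and $\operatorname{Re}\tilde G$ in the role of $h$. Assumptions 2 and 3 are immediate. Assumption 1 holds for these reasons:

- On the roof, $b'\le C$.
- On the retained old colours, $b'<R<C$.
- The directions created by Lemma 2 are close to $\mathbf b$, so they are not parallel to the plane $b=C$.
- No direction is parallel to $\mathbf t$, by genericity.

Lemma 1(a), applied to the disc $E'\cap\{b'-C\ge\delta''\}$ for small $\delta''>0$, supplies the required shear. A final application of Lemma 2 removes the new defect. All boundary adjustments are arbitrarily small, so $Z$ remains in the interior. ∎

## 6. Enlarging the domain

Lemma 4 does not move the old vertices. We move them by changing the position of $P$ in $M$ conformally.

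**Lemma 5.** *Let $(P,u)$ be a polygon. Let $N$ be a smoothly bounded domain such that $P\subset\operatorname{int}N$ is a homotopy equivalence, and let $Z\subset\operatorname{int}N$ be compact.*

*Then there is a polygon $(P',u')$, with $u'$ approximating $u$ and $P'\subset\operatorname{int}N$ a homotopy equivalence, having the following property. There are pairwise disjoint closed discs $\Delta_\alpha$, one for each side $\alpha$ of $P'$, such that $\Delta_\alpha\cap P'$ is an arc in the interior of $\alpha$ and*
$$Z\subset\bigcup_\alpha\operatorname{int}(P'\cup\Delta_\alpha).$$

*Proof.* Join the vertices $p_k$ to $\partial N$ by disjoint smooth arcs $\lambda_k$ outside $P$, not tangent to $\partial P$. On each arc mark an interior point from which onwards the arc misses $Z$. Take disjoint disc neighbourhoods $U_k\Subset\operatorname{int}N$ of the initial portions, up to the marked points. On $U_k$ choose an orientation-preserving bi-Lipschitz chart in which $P$ is $\{\operatorname{Re}z\le0\}$, the arc $\lambda_k$ is the nonnegative real axis, and the marked point is $1$.

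*A quasiconformal finger.* For small $w>0$ there is a quasiconformal homeomorphism
$$f_w:\{\operatorname{Re}z\le0\}\to\{\operatorname{Re}z\le0\}\cup\big([0,1+w]\times[-w,w]\big)$$
that commutes with conjugation, is the identity for $|z|\ge2w$, and has dilatation bounded independently of $w$. To construct it, use $-(2w/\pi)\log(-z/w)$ on the half-annulus $we^{-\pi/(2w)}\le|z|\le w$. Its image is $[0,1]\times[-w,w]$. On the half-annulus $w\le|z|\le2w$ and on the innermost half-disc, use rescalings of fixed symmetric bi-Lipschitz maps with matching boundary values.

Replace $f_w$ by $f_w(z-\epsilon)+\epsilon$, where $0<\epsilon<w$ is so small that the image of $0$ exceeds $1$. Extending by the identity gives a quasiconformal embedding $f$ of a *neighbourhood* of $P$. The tail of $\lambda_k$ starting at $f(p_k)$ misses $Z$ and meets $f(P)$ only at its initial point. These tails cut the annuli $N\setminus\operatorname{int}f(P)$ into discs, one for each side.

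*Making it conformal.* Let $\mu$ be the Beltrami coefficient of $f^{-1}$, extended by zero. Its norm is bounded by a constant less than $1$ independent of $w$, and its support shrinks to the segments $[0,1]$ as $w\to0$. In a holomorphic coordinate on each $U_k$, take the principal solution $\gamma$ of the Beltrami equation with coefficient $\mu$. Then $\gamma\to\mathrm{id}$ uniformly.

Choose closed discs $B_k'\Subset B_k\Subset U_k$ containing these segments in their interiors. Apply (S) to $\gamma$, with
$$A=N\setminus\bigcup\operatorname{int}B_k',\qquad B=\bigcup B_k .$$
In the notation of (S), the maps $\alpha^{-1}$ on $A$ and $\beta^{-1}\circ\gamma$ on $B$ fit together to a map $g$ with Beltrami coefficient $\mu$. It is injective near each of $A$ and $B$, and uniformly close to the identity, so it is injective on $N$. Thus $\varphi=g\circ f$ is injective and holomorphic near $P$. It tends to the identity on compact subsets of $\operatorname{int}P$.

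Put $P'=\varphi(P)$ and $u'=u\circ\varphi^{-1}$. For small $w$ we have $Z\subset\operatorname{int}g(N)$, and the images of the tails under $g$ miss $Z$. These images cut $g(N)\setminus\operatorname{int}P'$ into discs. Slightly smaller discs serve as the $\Delta_\alpha$. ∎

**Proposition 6.** *Let $(P,u)$ be nice, let $N$ be a smoothly bounded Runge domain such that $P\subset\operatorname{int}N$ is a homotopy equivalence, and let $Z\subset\operatorname{int}N$ be compact. Then there is a nice pair $(P',u')$ such that $P'$ is Runge, $Z\subset\operatorname{int}P'$, and $u'$ approximates $u$.*

*Proof.* Apply Lemmas 2 and 5, and call the result $(P,u)$ again. Write $Z$ as a union of compact sets $Z_\alpha\subset\operatorname{int}(P\cup\Delta_\alpha)$. We treat these finitely many sides in turn.

Before each step, use (M) to approximate the current CMI by one defined on $M$. Perturb the directions and reflatten the untreated sides, so that the next side is generic. Move the remaining discs with their sides by a small ambient isotopy. Then apply Lemma 4, so that the new interior contains $Z_\alpha$ and all sets already treated.

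The other discs are disjoint from $\alpha\cup\Delta_\alpha$, and Lemma 4 can retain any compact subset of the old interior. So the hypotheses for the untreated sides persist. All the domains are isotopic, hence Runge. ∎

## 7. Attaching a handle

**Lemma 7.** *Let $(P,u)$ be nice, and let $\lambda$ be an arc attached to $P$ at its two ends, with $P\cup\lambda$ Runge. Then there is a nice pair $(P',u')$ such that $u'$ approximates $u$ and $P'$ is isotopic to a regular neighbourhood of $P\cup\lambda$.*

*Proof.* We may assume that $(P,u)$ is a polygon with generic sides. After an isotopy, $\lambda$ is smooth and its ends $p,q$ are attached transversally at interior points of two different sides. Label these sides $0$ and $4$, and reserve the labels $1,2,3$ for new colours. Let $\Pi_0,\Pi_4$ be the planes of the two sides.

*Step 1: a chain of lines.* Choose $p',q'\in\lambda$ close to $p,q$. Give the short arcs $pp'$ and $q'q$ the colours $0$ and $4$. By thickening, the lines through these arcs and through $\partial P$ still have the disjointness properties in (N1) and (N2). Let $\Sigma$ be the union of all these lines with $v(P)\cup K$.

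Put $\Lambda_0=L_0(p')$ and $\Lambda_4=L_4(q')$. Let $\Pi_0',\Pi_4'$ be the planes through these lines parallel to $\Pi_0,\Pi_4$. By genericity, $\Sigma\cap\Pi_0'$ is the union of $\Lambda_0$ and a bounded set. The analogous statement holds for $\Pi_4'$.

Choose generic directions $d_1$ parallel to $\Pi_0$ and $d_3$ parallel to $\Pi_4$. Their span contains no old direction. A distant line $\Lambda_1\subset\Pi_0'$ with direction $d_1$ meets $\Sigma$ only on $\Lambda_0$. A distant line $\Lambda_3\subset\Pi_4'$ with direction $d_3$ meets $\Sigma$ only on $\Lambda_4$, and is skew to $\Lambda_1$.

Fix $z_1\in\Lambda_1$ and $z_3\in\Lambda_3$. Let $\Lambda_2$, with direction $d_2$, be the line through $z_1+Rd_1$ and $z_3+Rd_3$. For large $R$ it misses $\Sigma$. Indeed, after rescaling by $1/R$ it converges to the line through the points $d_1$ and $d_3$, which is skew to $\mathbb Rd_j$ for every old colour $j$.

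Thus consecutive lines $\Lambda_k$ meet, and nonconsecutive ones are skew. In particular, any three consecutive directions are linearly independent.

*Step 2: a curve.* Follow $v(\lambda)$ from $p$ to $p'$, then the chain of lines, then $v(\lambda)$ from $q'$ to $q$. This path has five consecutive portions $\Gamma_0,\dots,\Gamma_4$. For $1\le k\le4$ put $t_k=\pm\det(d_{k-1},d_k,\cdot)$. Choose the signs so that $t_1$ increases along $pp'$ and $t_4$ increases along $q'q$. Then $t_k$ is nondecreasing on $\Gamma_{k-1}\cup\Gamma_k$, being constant on the straight segments there.

Any three consecutive functionals $t_k$ are independent. We can therefore make a $C^0$-small perturbation, fixed near the ends, to a smooth path $\Gamma$ such that

$(**)$ $t_k$ has positive derivative along $\Gamma_{k-1}\cup\Gamma_k$ for $1\le k\le4$.

To do so, add to the velocity on each segment a small vector on which the relevant $t_k$ are positive. Round each corner through a velocity on which the relevant functionals, at most three, are positive. Absorb the resulting small displacement in the two end arcs, where the inequality is already strict.

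Give $\Gamma_k$ colour $k$. The lines through distinct points of $v(\partial P)\cup\Gamma$ are disjoint. For equal or consecutive colours among $0,\dots,4$, this follows from $(**)$ and the flatness of the two attaching sides. In the remaining cases it follows from Step 1 and stability. The new lines also miss $K\cup v(P)$, except at the two attaching points.

*Step 3: a minimal band.* Parametrize $\Gamma$ by $\lambda$, with parameter $\tau$. Let $\nu$ be the rotation of $\partial_\tau$ by a right angle in $M$. Choose a smooth field $n$ along $\Gamma$ that equals $dv(\nu)$ near the ends and satisfies $\det(\Gamma_\tau,n,d_k)\ne0$ on $\Gamma_k$.

Such a field exists. Fix a sign for each $k$, those for $k=0,4$ being dictated by the ends. The resulting conditions on $n$ are convex. They are compatible at the junctions, because $\Gamma_\tau,d_{k-1},d_k$ are independent there. Now use a partition of unity.

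Add smooth fourth components to $\Gamma$ and $n$, agreeing with $u_4$ and $du_4(\nu)$ near the ends. This gives a curve $\hat\Gamma$ and a field $\hat n$ in $\mathbb R^4$. In the half-plane $\mathbb R\hat\Gamma_\tau+\mathbb R_{>0}\hat n$, take the vector orthogonal to $\hat\Gamma_\tau$ and of the same length. Prescribing it as the derivative in direction $\nu$ gives data as in (M), after a slight enlargement of $P$. Let $u'$ be a close approximating CMI.

The map $v'$ embeds a neighbourhood of $P\cup\lambda$. Each $\pi_jv'$ is single-sheeted along the set of colour $j$ in $P\cup\lambda$. Attach to $P$ a sufficiently thin band around $\lambda$, with edges $C^1$-close to $\lambda$. On each edge, change from colour $k-1$ to colour $k$ where $t_k\circ v'$ takes its value at the corresponding junction of $\lambda$.

By thickening and $(**)$, the resulting pair is nice up to four defects, between the colours $(0,1)$, $(1,2)$, $(2,3)$ and $(3,4)$. Apply Lemma 2 to the colours $0,1,2,3$ in this order. Each has exactly one remaining defect when its turn comes. ∎

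## 8. Increasing the distance to the boundary

**Lemma 8.** *For every nice pair $(P,u)$ there is a nice pair $(P',u')$ such that $P'\supset P$ is isotopic to $P$, the map $u'$ approximates $u$, and $\operatorname{dist}_{u'}(\overline W,\partial P')>1$, after an arbitrarily small initial adjustment of $\partial P$.*

*Proof.* By Lemma 2 we may assume that each colour is a single arc.

*Step 1: the vertices.* Let $p\in A_i\cap A_j$ be a vertex. Choose Euclidean coordinates in which $d_i$ is parallel to $\mathbf b$ and $t$ is a multiple of $\ell_{ij}-\ell_{ij}(p)$. By nondegeneracy, the zeros of $(\partial a)^2+(\partial t)^2$ are isolated. After moving the vertex slightly along $\partial P$, we may assume that it is not one of them.

By (N3), the level curve $t=0$ leaves $P$ at $p$, transversally to both boundary arcs. Let $\lambda$ be a short outward piece of this curve, and apply Lemma 1(b).

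Both $\pi_iv'$ and $\pi_jv'$ are local diffeomorphisms along $\lambda$. Indeed, each has $t$ as a component, $t$ vanishes on $\lambda$ with $dt\neq0$, and the derivative of each map along $\lambda$ is nonzero. Also, $v'-v$ is small and has small Lipschitz constant on $P\cup\lambda$. So these maps are single-sheeted in $P\cup\lambda$ along $A_i\cup\lambda$ and $A_j\cup\lambda$ respectively.

Attach a thin finger around $\lambda$ whose boundary crosses $t=0$ once, transversally, at its tip. Give each edge of the finger the colour of the adjoining arc. The sign of $t$ gives (N2) and (N3) for $i$ and $j$. The remaining conditions hold by stability, since the image of the finger under $v'$ is close to $v(p)$. If the finger is thin enough, its tip is at $u'$-distance greater than $1$ from $P$.

Do this successively at all the original vertices, and rename the result $(P,u)$. Every vertex is now at distance greater than $1$ from $\overline W$.

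*Step 2: the arcs.* Choose closed subarcs $\alpha_i\subset\operatorname{int}A_i$ such that the compact set $\partial P\setminus\bigcup\operatorname{int}\alpha_i$ is at distance greater than $1$ from $\overline W$. Choose disjoint compact neighbourhoods $U_i$ of $\alpha_i$ in $P$, disjoint from $\overline W$ and from the other colours, such that:

- $\pi_iv$ is single-sheeted along $U_i$ in $P$;
- the lines $L_i(x)$, for $x\in U_i$, miss $K$;
- $\ell_{ij}(U_i)\cap\ell_{ij}(A_j\cup U_j)=\emptyset$ for $j\ne i$.

Join the ends of $\alpha_i$ by a crosscut $\sigma_i$ of $P$, close to $\alpha_i$, that has *no rectifiable subarc*. Let $C_i\subset U_i$ be the relatively open part of $P$ that it cuts off. This set includes $\operatorname{int}\alpha_i$.

Consider a shear along $d_i$ that changes $u$ sufficiently little on $P\setminus C_i$. It leaves $\pi_iv$ and every $\ell_{ij}$ unchanged. It therefore preserves niceness and the three properties above.

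Apply Lemma 1(a) for each $i$ in turn, with $F=P\setminus C_i$, $N=P$, and a large closed disc in $C_i$. Let these discs exhaust the sets $C_i$, let $R\to\infty$, and let the approximation errors tend to zero. We obtain nice pairs $(P,u^{(k)})$ such that:

- $u^{(k)}\to u$ in $C^1$ on $P\setminus\bigcup C_i$;
- $\pi_iv^{(k)}\to\pi_iv$ in $C^1$ on $\overline{C_i}$;
- the induced metrics tend to infinity uniformly on compact subsets of each $C_i$.

The first two properties bound the induced metrics below by a fixed metric on $P$.

Suppose that for infinitely many $k$ there is a path $\gamma_k$ from $\overline W$ to $\partial P$ of $u^{(k)}$-length at most $1$. After reparametrization, a subsequence converges uniformly to a rectifiable path $\gamma$. By the third property, $\gamma$ misses every $C_i$. It therefore ends outside $\bigcup\operatorname{int}\alpha_i$, and so its $u$-length exceeds $1$.

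On the other hand, no nonconstant subpath of $\gamma$ lies in $\bigcup\sigma_i$. So the length of $u\circ\gamma$ can be computed from inscribed polygons using only times $\tau$ with $\gamma(\tau)\notin\bigcup\overline{C_i}$. At such times $u^{(k)}(\gamma_k(\tau))\to u(\gamma(\tau))$. The length is therefore at most $1$, a contradiction. Take $u'=u^{(k)}$ with $k$ large. ∎

## 9. Proof of the theorem

In a local coordinate on $M$, the map
$$z\longmapsto\big(z+\bar z^4/4,\ z^2/2-\bar z^3/3\big)\in\mathbb C^2=\mathbb R^4$$
is a nondegenerate CMI. Its first two real components embed a small closed disc $P_1$. With a single colour, this gives a nice pair $(P_1,u^{(1)})$ for $K_0=W_0=\emptyset$. Choose a compact exhaustion $M_1\subset M_2\subset\cdots$ of $M$, with $M_1$ a disc in $\operatorname{int}P_1$.

Suppose that $(P_n,u^{(n)})$ is nice for $(K_{n-1},W_{n-1})$, that $P_n$ is Runge, and that $M_n\subset\operatorname{int}P_n$. For $n>1$, suppose also that $\partial P_n$ is at distance greater than $1$ from $\overline W_{n-1}$.

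The union of the boundary lines is closed and misses $K_{n-1}\cup v^{(n)}(M_n)$. Choose a compact neighbourhood $K_n$ of the latter set that still misses these lines. Then choose an open set $W_n\Subset\operatorname{int}P_n$ containing $M_n$, $\overline W_{n-1}$ and $P_n\cap(v^{(n)})^{-1}(K_n)$. The pair is nice for $(K_n,W_n)$. If $W_n$ is large enough, we have:

1. $v^{(n)}$ embeds $\overline W_{n-1}$, and $v^{(n)}(M_n)\subset\operatorname{int}K_n$.
2. $v^{(n)}(\overline W_n\setminus W_{n-1})\cap K_{n-1}=\emptyset$.
3. $\operatorname{dist}_{u^{(n)}}(\overline W_{n-1},\partial W_n)>1$, for $n>1$.

Choose a smoothly bounded Runge domain $N$ containing $P_n\cup M_{n+1}$ in its interior. Every component of $N\setminus\operatorname{int}P_n$ meets both $\partial P_n$ and $\partial N$. So, up to isotopy, $N$ is obtained from $P_n$ by attaching finitely many $1$-handles, and all the intermediate domains are Runge.

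Work with $(K,W)=(K_n,W_n)$. Apply Lemma 7 to each handle, then Proposition 6 with $Z=M_{n+1}$, and then Lemma 8. The result is a pair $(P_{n+1},u^{(n+1)})$ satisfying the induction hypotheses, with $u^{(n+1)}$ as close to $u^{(n)}$ in $C^1(\overline W_n)$ as we wish.

Properties 1–3 are open in $C^1(\overline W_n)$. Choose the errors summable, and so small that for each $n$ the sum of the errors from stage $n$ onwards preserves them. The maps $u^{(n)}$ then converge locally uniformly on $M$ to a conformal harmonic map $u$ satisfying 1–3 for every $n$.

By property 1, $v$ is an injective immersion. By property 2, $v(M\setminus W_n)$ misses $K_n$, which is a neighbourhood of $v(M_n)$. So if $v(x_k)\to v(x)$ with $x\in M_n$, then $x_k$ eventually lies in the compact set $\overline W_n$, and hence $x_k\to x$. Thus $v$ is an embedding, and so is $u$.

Finally, by property 3, every divergent path in $M$ has infinite $u$-length. So $u$ is complete. ∎
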